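\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hvol}{h_{\mathrm{vol}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\title[Entropy-expansiveness without conjugate points]{Entropy-expansiveness for geodesic flows without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of a closed Riemannian manifold without conjugate points is entropy-expansive, in every dimension and at every scale in the universal cover. We also show that the entropy of each invariant measure can be computed in the fundamental group. This has consequences for equilibrium states, for entropy rigidity, and for the uniqueness of the measure of maximal entropy.
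\end{abstract}

\maketitle

\section{Introduction}

The complexity of a geodesic flow can be read in three places: in the Jacobi equation, in the orbit structure, and in the fundamental group. In negative curvature the three readings agree, largely because two geodesics that stay close forever must coincide. Here we examine what is left of this agreement when one only assumes that there are no conjugate points. The flow need not then be expansive or partially hyperbolic, and the norm of a Jacobi field need not be convex.

Bowen \cite{Bo1} introduced a substitute for expansiveness. A map is \emph{entropy-expansive} if, for some $\epsilon>0$, the points whose orbits remain within $\epsilon$ of any given orbit form a set of zero topological entropy. Such sets are called Bowen sets. For an entropy-expansive map, all the entropy is visible at one fixed scale.

Knieper \cite{Kn2} established this property for geodesic flows in nonpositive curvature. Liu and Wang \cite{LW} extended it to manifolds with bounded asymptote, which include those without focal points, and to surfaces without conjugate points; see also \cite{GKOS}. These proofs rely either on a uniform bound for the distance between asymptotic geodesics or on the way geodesics are ordered in a plane. Neither tool is available in general, and \cite{BBB,Bur} show how much of the geometry of nonpositive curvature can fail. To our knowledge the question has remained open in dimension three and higher, even for analytic metrics. General smooth theory gives less. For $C^\infty$ maps the entropy of Bowen sets tends to zero with the scale \cite{Bu}, but it need not vanish. For $C^{1+\alpha}$ maps, Luo and Yang \cite{LY} recently obtained symbolic extensions, but these need not be principal.

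Our starting point is the work of D\'iaz, Fisher, Pacifico and Vieitez \cite{DFPV} on diffeomorphisms whose center splits into dominated one-dimensional bundles. They study a Bowen set through curves of orbits that remain close to the reference orbit. Along such a curve the non-central directions behave hyperbolically and leave no freedom, and the remaining central direction is too small to carry entropy. We use hyperbolic directions to a similar end, in a setting with no domination and no invariant center foliation. Our curves come from moving the endpoints of a geodesic segment, and the hyperbolic directions come from the Oseledets theorem. The center may have any dimension, but its cost is subexponential.

Throughout, $M$ is a closed connected manifold of dimension $m\ge2$, with a Riemannian metric $g$ of class $C^{2+\alpha}$, $0<\alpha<1$, that has no conjugate points. We write $X$ for the universal cover, $d$ for its distance, and $G$ for the group of deck transformations. The geodesic with initial vector $v$ is $\gamma_v$, and $f$ is the time-one map of the geodesic flow, on $SM$ or on $SX$. For $v\in SX$ and $R>0$ let
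\[
B_n(v,R)=\{w\in SX:\ d(\gamma_v(j),\gamma_w(j))\le R\ \text{ for } j=0,\dots,n\}.
\]
Let $s_n(Y,\delta)$ be the largest cardinality of an $(n,\delta)$-separated subset of $Y$.

\begin{thm}\label{t.main}
The geodesic flow of $M$ is entropy-expansive. Moreover, for all $R>0$ and $\delta>0$,
\begin{equation}\label{e.main}
\lim_{n\to\infty}\frac1n\log\,\sup_{v\in SX}s_n\big(B_n(v,R),\delta\big)=0 .
\end{equation}
\end{thm}

The radius $R$ is arbitrary, and nothing is assumed about $G$. The hypothesis on conjugate points cannot be dropped: \eqref{e.main} fails for large $R$ on any two-sphere with positive entropy, such as those in \cite{KW}.

By \cite{Bo1,Mi} the entropy function of an entropy-expansive map is upper semicontinuous, and by \cite{BFF} such a map has a principal symbolic extension. This gives a first consequence, which for $C^\infty$ metrics also follows from \cite{Bu}.

\begin{cor}\label{c.eq}
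Every continuous potential on $SM$ has an equilibrium state for the geodesic flow, and $f$ has a principal symbolic extension.
\end{cor}

Freire and Ma\~n\'e \cite{FM} proved that $\htop(f)$ equals the volume entropy $\hvol(g)$, which is the exponential growth rate of the orbits of $G$ in $X$. Our method gives a version of their theorem for each invariant measure and each compact invariant set. Fix a bounded Borel set $D\subset X$ that meets every $G$-orbit exactly once. For $v\in SM$ let $\tilde v$ be its lift based in $D$, and define $\Theta_n(v)\in G$ by
\[
\gamma_{\tilde v}(n)\in\Theta_n(v)D,\qquad n\in\mathbb Z .
\]
Let $H_\mu(\Theta_n)$ be the Shannon entropy of this random variable.

\begin{thm}\label{t.formula}
For every $f$-invariant probability measure $\mu$ on $SM$,
\[
h_\mu(f)=\lim_{n\to\infty}\frac1nH_\mu(\Theta_n)=\inf_{n\ge1}\frac1nH_\mu(\Theta_n).
\]
For every nonempty compact $f$-invariant set $\Lambda\subset SM$,
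\[
\htop(f|_\Lambda)=\lim_{n\to\infty}\frac1n\log\#\Theta_n(\Lambda).
\]
\end{thm}

The next corollary extends comparison results obtained under curvature hypotheses by Katok \cite{Ka} and Knieper \cite{Kn1}. Its second part is Katok's entropy rigidity in a conformal class, for metrics that are only assumed to have no conjugate points. We write $h_L$ for the entropy of the Liouville measure.

\begin{cor}\label{c.rigid}
Let $g'$ be any Riemannian metric on $M$.
\begin{enumerate}
\item[(a)] Every probability measure $\mu$ invariant under the geodesic flow of $g$ satisfies $h_\mu(f)\le\hvol(g')\int|v|_{g'}\,d\mu(v)$.
\item[(b)] Suppose that $g'$ is locally symmetric of negative curvature, and that $g\ne g'$ is conformal to $g'$ with the same volume. Then $h_L(g)<\htop(g')<\htop(g)$.
\end{enumerate}
\end{cor}

Suppose now that $G$ is Gromov hyperbolic. Each $v\in SX$ has a pair of endpoints $e(v)=(v^-,v^+)$ in $\partial X\times\partial X$. Let $\nu$ be a Patterson--Sullivan measure on $\partial X$. Let $\cE\subset SM$ be the set of vectors whose lifted geodesic is the only one with its endpoints. The lift to $SX$ of a measure $\mu$ is denoted by $\tilde\mu$.

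\begin{cor}\label{c.mme}
Assume that $G$ is Gromov hyperbolic, and let $\mu$ be a measure of maximal entropy of the geodesic flow.
\begin{enumerate}
\item[(a)] The measures $e_*\tilde\mu$ and $\nu\times\nu$ have the same null sets.
\item[(b)] If $\mu(\cE)>0$, then $\mu$ is the only measure of maximal entropy. This is the case whenever $\cE$ has nonempty interior.
\end{enumerate}
\end{cor}

In higher dimensions, Climenhaga, Knieper and War \cite{CKW} proved uniqueness under four hypotheses: a background metric of negative curvature, divergence of geodesic rays, residual finiteness of $G$, and an entropy gap for measures that are not carried by the expansive set. Corollary~\ref{c.mme} replaces the first by hyperbolicity of $G$, removes the next two, and weakens the last to a condition on a single measure. Other criteria appear in \cite{MR}, and one involving the interior of $\cE$, under the divergence hypothesis, has been announced by Knieper.

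We do not prove uniqueness without the condition on $\cE$, and our proofs use the H\"older continuity of the curvature. Two questions thus remain.

\begin{que}
If $G$ is Gromov hyperbolic, is $\nu\times\nu$-almost every pair of boundary points joined by only one geodesic? Does Theorem~\ref{t.main} hold for metrics that are only $C^2$?
\end{que}

Section~\ref{s.background} collects the background, including an estimate for geodesics with nearby endpoints. Theorem~\ref{t.main} is proved in Section~\ref{s.proof}. Theorem~\ref{t.formula} and Corollaries~\ref{c.rigid} and~\ref{c.mme} are proved in Section~\ref{s.formula}.

\section{Definitions and background}\label{s.background}

\subsection{Entropy}

We identify $SM$ with the smooth manifold of oriented tangent directions of $M$. Then $f$ is a $C^{1+\alpha}$ diffeomorphism. Fix a smooth Riemannian metric on $SM$ for which the projection to $M$ does not increase lengths. Let $\dist$ denote the resulting distance on $SM$ and on $SX$, and put
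\[
\dist_n(v,w)=\max_{0\le j\le n}\dist(f^jv,f^jw).
\]
A set is \emph{$(n,\delta)$-separated} if $\dist_n(v,w)\ge\delta$ for any two distinct points $v,w$ in it. The entropy of a set $Y$ is
\[
h(f,Y)=\lim_{\delta\to0}\ \limsup_{n\to\infty}\frac1n\log s_n(Y,\delta).
\]
For $v\in SM$ the \emph{Bowen set} of radius $\epsilon$ is
\[
\Gamma^+_\epsilon(v)=\{w\in SM:\ \dist_n(v,w)\le\epsilon\ \text{ for all } n\ge0\}.
\]
The flow is \emph{entropy-expansive} if there is $\epsilon>0$ such that $h(f,\Gamma^+_\epsilon(v))=0$ for all $v$.

Let $L$ be a Lipschitz constant for $f$ on $SX$. Fix $\epsilon_0>0$ such that $(L+1)\epsilon_0$ is smaller than the distance between any two distinct lifts of a point of $SM$. Induction on $n$ gives the following \emph{lifting property}: if $\dist_n(v,w)\le\epsilon_0$ in $SM$, then any lifts of $v$ and $w$ at distance at most $\epsilon_0$ satisfy the same inequality in $SX$.

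We write $\beta(p)=-p\log p-(1-p)\log(1-p)$, and use two elementary facts, valid for $p\le1/2$. A set with $n$ elements has at most $e^{n\beta(p)}$ subsets of size at most $pn$. If the atom of a finite partition $\cP$ can be guessed from the atom of $\cQ$ with probability of error at most $p$, then $H_\mu(\cP\,|\,\cQ)\le\beta(p)+p\log\#\cP$. The latter is Fano's inequality.

\subsection{Geodesics and their endpoints}

Since there are no conjugate points, $v\mapsto(\gamma_v(0),\gamma_v(1))$ is a $C^1$ diffeomorphism from $TX$ onto $X\times X$. Two distinct points $x,y$ are therefore joined by a unique geodesic, and every geodesic of $X$ is minimizing. The initial unit vector $V(x,y)$ of the geodesic from $x$ to $y$ is a $C^1$ function of $(x,y)$.

The gradient of $d(\cdot,y)$ at $x$ is $-V(x,y)$, so $d(\cdot,y)$ is $C^2$ away from $y$. As $M$ is compact, the derivative of $V$ and the Hessian of $d(\cdot,y)$ are uniformly bounded on the set $\{1/4\le d(x,y)\le2\}$.

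The following lemma is a form of the classical corner-cutting estimate for minimizers; compare \cite{Mat}. What matters is that the constant does not depend on $n$.

\begin{lem}\label{l.ends}
There is $C_0$ with the following property. Let $v,w\in SX$, $n\ge1$ and $0<r\le1/10$. If
\[
d(\gamma_v(0),\gamma_w(0))\le r\quad\text{and}\quad d(\gamma_v(n),\gamma_w(n))\le r,
\]
then $\dist(v,w)\le C_0\sqrt r$ and $\dist(f^nv,f^nw)\le C_0\sqrt r$.
\end{lem}

\begin{proof}
Put $p=\gamma_v(-1)$, $x=\gamma_w(0)$ and $q=\gamma_w(1)$. Both geodesics are minimizing, so
\[
d(p,q)\ge d(p,\gamma_v(n))-r-d(\gamma_w(n),q)=(n+1)-r-(n-1)=2-r .
\]
The function $F(z)=d(p,z)+d(z,q)-d(p,q)$ is nonnegative, and $F(x)\le2r$. Its Hessian is bounded on the ball $B(x,1/2)$ by a uniform constant $K$. Moving a distance $\sqrt r$ from $x$ in the direction of $-\nabla F(x)$ gives
\[
0\le2r-\sqrt r\,|\nabla F(x)|+Kr/2 .
\]
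Since $\nabla F(x)=-V(x,p)-w$, the unit vectors $w$ and $-V(x,p)$ differ by at most $(2+K/2)\sqrt r$. Also $v=-V(\gamma_v(0),p)$, and this vector lies within a uniform multiple of $r$ from $-V(x,p)$. This proves the first estimate. The second follows by applying the first to the reversed geodesics.
\end{proof}

The lemma says nothing about intermediate times, when the two geodesics could a priori be far apart.

\subsection{Regular orbits}

Call $v$ \emph{regular} if there is a $Df$-invariant splitting $E^{cs}_j\oplus E^u_j$ of the tangent spaces at the points $f^jv$, $j\ge0$, whose projections $P_j$ and $Q_j$ have the following property. For every $\eta>0$ and all large $n$,
\begin{equation}\label{e.reg}
\|Df^{j-i}P_i\|\le e^{\eta n}\quad\text{and}\quad\|Df^{i-j}Q_j\|\le e^{\eta n}
\qquad\text{for } 0\le i\le j\le n .
\end{equation}
One of the two bundles is allowed to be trivial. The definition makes sense in $SM$ and in $SX$.

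\begin{lem}\label{l.reg}
For every $f$-invariant probability measure, almost every point is regular.
\end{lem}

\begin{proof}
By the Oseledets theorem \cite{BP}, at almost every $v$ the tangent space is a direct sum of subspaces $E_\lambda$ with the following property. For each $\kappa>0$ there is $C$ such that, for $j\ge0$ and unit vectors $z\in E_\lambda$,
\[
C^{-1}e^{(\lambda-\kappa)j}\le|Df^jz|\le Ce^{(\lambda+\kappa)j},
\]
and the projection onto $Df^jE_\lambda$ along the other subspaces has norm at most $Ce^{\kappa j}$.

Let $E^{cs}_j$ be the sum of the $Df^jE_\lambda$ with $\lambda\le0$, and let $E^u_j$ be the sum of the others. For $0\le i\le j\le n$, the quotient $|Df^jz|/|Df^iz|$ is at most $C^2e^{2\kappa n}$ when $\lambda\le0$. Its inverse obeys the same bound when $\lambda>0$. Both norms in \eqref{e.reg} are therefore at most $2mC^3e^{3\kappa n}$, and it suffices to take $\kappa=\eta/4$.
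\end{proof}

\subsection{The boundary at infinity}\label{ss.boundary}

This subsection is needed only for Corollary~\ref{c.mme}. Assume that $G$ is Gromov hyperbolic. It is nonelementary, since $M$ is closed and aspherical of dimension at least two. Any two distinct points of $\partial X$ are joined by a geodesic, and the map $e$ is continuous. A sequence of geodesics whose endpoints converge to two distinct points meets a fixed ball.

Fix $o\in D$, write $h=\hvol(g)$, and set
\[
A_n=\{a\in G:\ |d(o,ao)-n|\le2\operatorname{diam}D\}.
\]
Then $\Theta_n$ and $\Theta_{-n}$ take values in $A_n$. For a large fixed $r$, let $O(a)\subset\partial X$ be the set of endpoints of rays from $o$ that meet the closed ball of radius $r$ about $ao$. We use the following standard facts.
\begin{enumerate}
\item[(i)] For $v\in SM$ and $n\ge0$ we have $\tilde v^{\pm}\in O(\Theta_{\pm n}(v))$. The sets $O(a)$, $a\in A_n$, overlap with multiplicity bounded independently of $n$. Their diameters tend to zero uniformly as $n\to\infty$.
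\item[(ii)] The probability measure $\nu$ has full support, and its class is $G$-invariant. There is $K\ge1$ such that $\#A_n\le Ke^{hn}$ and $\nu(O(a))\ge K^{-1}e^{-hn}$ for all $a\in A_n$ \cite{Co}.
\item[(iii)] The diagonal action of $G$ on $(\partial X\times\partial X,\nu\times\nu)$ is ergodic \cite{BF,CDST}.
\end{enumerate}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

The plan is to show that a regular geodesic segment is determined by its two endpoints, known with subexponential accuracy. Every long orbit consists mostly of segments with this property. Inside $B_n(v,R)$ the endpoints of these segments range over balls of radius $R$, so few bits are needed to describe them.

\subsection{Hyperbolic-like behavior near regular orbits}

We first consider orbits that remain in a thin tube around a regular one. Their unstable component is controlled from the final time, and their stable and central components from the initial time.

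\begin{lem}\label{l.tube}
Let $v\in SX$ be regular and let $\eta>0$. For all large $n$, every $w\in SX$ with $\dist_n(v,w)\le e^{-2\eta n/\alpha}$ satisfies
\[
\dist_n(v,w)\le2e^{\eta n}\big(\dist(v,w)+\dist(f^nv,f^nw)\big).
\]
\end{lem}

\begin{proof}
Let $z_j$ represent $f^jw$ in normal coordinates for $\dist$ centered at $f^jv$. Thus $|z_j|=\dist(f^jv,f^jw)$. Put $Z=\max_{0\le j\le n}|z_j|$. Since $f$ is $C^{1+\alpha}$, there is a uniform constant $K$ such that
\[
z_i=Df\,z_{i-1}+\xi_i,\qquad|\xi_i|\le KZ^{1+\alpha},\qquad1\le i\le n .
\]
Here and below, derivatives are taken along the orbit of $v$. The splitting is invariant, so variation of constants gives
\begin{align*}
P_jz_j&=Df^{j}P_0z_0+\sum_{i=1}^{j}Df^{j-i}P_i\xi_i,\\
Q_jz_j&=Df^{j-n}Q_nz_n-\sum_{i=j+1}^{n}Df^{j-i}Q_i\xi_i .
\end{align*}
Adding these and using \eqref{e.reg}, we get
\[
Z\le e^{\eta n}(|z_0|+|z_n|)+nKe^{\eta n}Z^\alpha\cdot Z .
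\]
By hypothesis $nKe^{\eta n}Z^\alpha\le nKe^{-\eta n}$. This is at most $1/2$ for large $n$, and the lemma follows.
\end{proof}

Lemma~\ref{l.tube} holds for any $C^{1+\alpha}$ diffeomorphism. It does not exclude an orbit that leaves the tube and later returns, which is what happens in a horseshoe.

\subsection{End of the proof of Theorem~\ref{t.main}}

The absence of conjugate points rules out such returns.

\begin{prop}\label{p.pin}
Let $v\in SX$ be regular and let $\epsilon>0$. For all large $n$, every $w\in SX$ with
\begin{equation}\label{e.close}
d(\gamma_v(0),\gamma_w(0))\le e^{-\epsilon n}\quad\text{and}\quad d(\gamma_v(n),\gamma_w(n))\le e^{-\epsilon n}
\end{equation}
satisfies $\dist_n(v,w)<e^{-\epsilon n/4}$.
\end{prop}

We first deduce the theorem, and prove the proposition at the end of the section.

Given $\epsilon,\delta>0$, let $U_n=U_n(\epsilon,\delta)$ be the set of $v\in SX$ such that every $w$ satisfying \eqref{e.close} has $\dist_n(v,w)<\delta$. This set is $G$-invariant, and we use the same name for its image in $SM$.

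The set $U_n$ is open. Indeed, suppose that $v_k\to v$, and that $w_k$ satisfies \eqref{e.close} for $v_k$ with $\dist_n(v_k,w_k)\ge\delta$. The sequence $(w_k)$ is bounded, and any of its limit points shows that $v\notin U_n$.

By Lemma~\ref{l.reg} and Proposition~\ref{p.pin}, for every $f$-invariant probability measure $\mu$,
\begin{equation}\label{e.ae}
\text{$\mu$-almost every $v$ belongs to $U_n$ for all large $n$.}
\end{equation}

The next lemma turns \eqref{e.ae} into a statement about all orbits. It plays the role that Pliss times play in \cite{DFPV}. A similar passage from almost every orbit to every orbit is used by Liao, Viana and Yang \cite{LVY}.

\begin{lem}\label{l.cut}
Let $0<\epsilon<1/6$ and $\delta>0$. For all large $n$ and every $w\in SX$, there are integers $0=t_0<t_1<\dots<t_k=n$, with $k\le3\epsilon n$, such that for each $i$ the length $\ell_i=t_i-t_{i-1}$ satisfies
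\[
\ell_i=1\qquad\text{or}\qquad f^{t_{i-1}}w\in U_{\ell_i}.
\]
\end{lem}

\begin{proof}
Fix an integer $\ell_*\ge1/\epsilon$. For $\ell\ge\ell_*$ let
\[
K_\ell=SM\setminus(U_{\ell_*}\cup\dots\cup U_\ell).
\]
These compact sets decrease. By \eqref{e.ae}, their intersection is null for every invariant probability measure.

We claim that there is $\ell^*$ such that, for all large $n$, every orbit segment of length $n$ visits $K_{\ell^*}$ at most $\epsilon n$ times. If not, then for each $\ell$ a limit of empirical measures is an invariant probability measure $\mu_\ell$ with $\mu_\ell(K_\ell)\ge\epsilon$. Any limit point $\mu$ of $(\mu_\ell)$ satisfies $\mu(K_\ell)\ge\epsilon$ for all $\ell$, because the sets are closed and nested. This is a contradiction.

Now choose the times successively. Suppose that $t=t_{i-1}<n$. If $t\le n-\ell^*$ and $f^tw$ does not project into $K_{\ell^*}$, take $\ell_i\in[\ell_*,\ell^*]$ with $f^tw\in U_{\ell_i}$. Otherwise take $\ell_i=1$. There are at most $n/\ell_*\le\epsilon n$ steps of the first kind, and at most $\epsilon n+\ell^*\le2\epsilon n$ of the second.
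\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Fix $R,\delta>0$. Since $M$ is compact, there is $C=C(R,\delta)\ge1$ such that, for every closed ball $B\subset X$ of radius $R$:
\begin{enumerate}
\item[(1)] for each $0<r\le1$, the ball $B$ has a partition into at most $Cr^{-m}$ sets of diameter at most $r$;
\item[(2)] the set of unit vectors based in $B$ has a partition into at most $C$ sets of diameter less than $\delta$.
\end{enumerate}
Fix such partitions for every ball and every $r$. Let $0<\epsilon<1/6$, let $n$ be large enough for Lemma~\ref{l.cut}, and let $v\in SX$.

We assign a code to each $w\in B_n(v,R)$. It consists of the times $t_0,\dots,t_k$ given by Lemma~\ref{l.cut}, together with a label for each interval $[t_{i-1},t_i]$. The labels refer to the balls of radius $R$ centered at $\gamma_v(t_{i-1})$ and $\gamma_v(t_i)$.
\begin{itemize}
\item If $\ell_i>1$, the label is the pair of cells in (1), with $r=e^{-\epsilon\ell_i}$, that contain $\gamma_w(t_{i-1})$ and $\gamma_w(t_i)$.
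\item If $\ell_i=1$, the label is the pair of cells in (2) that contain $f^{t_{i-1}}w$ and $f^{t_i}w$.
\end{itemize}

If $w$ and $w'$ have the same code, then $\dist_n(w,w')<\delta$. On intervals with $\ell_i>1$ this is the definition of $U_{\ell_i}$, and on the others it is immediate. Hence $s_n(B_n(v,R),\delta)$ is at most the number of codes.

There are at most $e^{n\beta(3\epsilon)}$ choices for the times. Given the times, the number of choices for the labels is at most
\[
\prod_{i=1}^kC^2e^{2m\epsilon\ell_i}\le C^{6\epsilon n}e^{2m\epsilon n}.
\]
Therefore, for all large $n$ and uniformly in $v$,
\[
\frac1n\log s_n(B_n(v,R),\delta)\le\beta(3\epsilon)+6\epsilon\log C+2m\epsilon .
\]
Since $C$ does not depend on $\epsilon$, letting $\epsilon\to0$ proves \eqref{e.main}.

Finally, let $v\in SM$. By the lifting property, every $(n,\delta)$-separated subset of $\Gamma^+_{\epsilon_0}(v)$ lifts to an $(n,\delta)$-separated subset of $B_n(\tilde v,\epsilon_0)$. Thus $h(f,\Gamma^+_{\epsilon_0}(v))=0$.
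\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.pin}]
Put
\[
r=e^{-\epsilon n},\qquad\eta=\alpha\epsilon/8,\qquad\rho=e^{-2\eta n/\alpha}=e^{-\epsilon n/4}.
\]
Let $w$ satisfy \eqref{e.close}. For $s\in[0,1]$, let $x_s$ run along the segment from $\gamma_v(0)$ to $\gamma_w(0)$, and let $y_s$ run along the segment from $\gamma_v(n)$ to $\gamma_w(n)$. Define
\[
w_s=V(x_s,y_s).
\]
This is a continuous curve in $SX$. By uniqueness of geodesics, $w_0=v$ and $w_1=w$.

We have $|d(x_s,y_s)-n|\le2r$. So $\gamma_{w_s}(n)$ lies within $2r$ of $y_s$, and hence within $3r$ of $\gamma_v(n)$. For large $n$, Lemma~\ref{l.ends} gives
\[
\dist(v,w_s)+\dist(f^nv,f^nw_s)\le2C_0\sqrt{3r}\qquad\text{for all } s\in[0,1].
\]

Consider the continuous function $Z(s)=\dist_n(v,w_s)$, which vanishes at $s=0$. If $Z(s)\le\rho$, then Lemma~\ref{l.tube} applies and yields
\[
Z(s)\le4\sqrt3\,C_0\,e^{\eta n}e^{-\epsilon n/2}\le7C_0\,e^{-3\epsilon n/8}<\rho,
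\]
provided that $n$ is large in terms of $v$ and $\epsilon$ alone. Thus $Z$ never takes the value $\rho$. By continuity the whole curve remains in the tube, and in particular $Z(1)<\rho$.
\end{proof}

\section{Proof of Theorem~\ref{t.formula} and its corollaries}\label{s.formula}

\subsection{Entropy in the fundamental group}

Each $\Theta_n$ takes finitely many values, and
\begin{equation}\label{e.cocycle}
\Theta_{n+k}(v)=\Theta_n(v)\,\Theta_k(f^nv).
\end{equation}
Hence $H_\mu(\Theta_n)$ and $\log\#\Theta_n(\Lambda)$ are subadditive in $n\ge1$. The limits in Theorem~\ref{t.formula} therefore exist and equal the corresponding infima.

\begin{proof}[Proof of Theorem~\ref{t.formula}]
Let $\bar h=\lim\frac1nH_\mu(\Theta_n)$. By \eqref{e.cocycle}, $\Theta_n$ is a function of $\Theta_1,\Theta_1\circ f,\dots,\Theta_1\circ f^{n-1}$. Thus $\bar h\le h_\mu(f)$.

For the converse it suffices to prove $h_\mu(f,\cP)\le\bar h$ for every finite partition $\cP$ of $SM$ whose boundary $\partial\cP$ is $\mu$-null. Fix $\epsilon,\delta>0$. Divide $D$ into at most $Ce^{m\epsilon n}$ Borel cells of diameter at most $e^{-\epsilon n}$, with $C$ independent of $n$. Let $\cQ_n$ be the partition of $SM$ that records $\Theta_n(v)$, the cell of $\gamma_{\tilde v}(0)$, and the cell of $\Theta_n(v)^{-1}\gamma_{\tilde v}(n)$. Then
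\[
H_\mu(\cQ_n)\le H_\mu(\Theta_n)+2m\epsilon n+2\log C .
\]

Choose a point $w_Q$ in each atom $Q$ of $\cQ_n$. If $v\in Q$, the lifts of $v$ and $w_Q$ satisfy \eqref{e.close}. If moreover $v\in U_n(\epsilon,\delta)$, then $\dist_n(v,w_Q)<\delta$. In that case, for $0\le j<n$, the points $f^jv$ and $f^jw_Q$ lie in the same atom of $\cP$, unless $f^jv$ belongs to the $\delta$-neighborhood $N_\delta$ of $\partial\cP$. So the atom of $f^{-j}\cP$ can be guessed from that of $\cQ_n$ with probability of error at most
\[
p_n=\mu(SM\setminus U_n)+\mu(N_\delta).
\]
By \eqref{e.ae}, $p_n\to\mu(N_\delta)$. For small $\delta$ and large $n$, Fano's inequality gives
\[
H_\mu\Big(\bigvee_{j=0}^{n-1}f^{-j}\cP\Big)\le H_\mu(\cQ_n)+n\big(\beta(p_n)+p_n\log\#\cP\big).
\]
Divide by $n$, let $n\to\infty$, and then let $\epsilon,\delta\to0$. This gives $h_\mu(f,\cP)\le\bar h$.

Now let $\Lambda$ be compact and invariant. For $\mu$ supported on $\Lambda$ we have $H_\mu(\Theta_n)\le\log\#\Theta_n(\Lambda)$. The variational principle then bounds $\htop(f|_\Lambda)$ by the growth rate of $\#\Theta_n(\Lambda)$.

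For the other inequality, consider the finite symmetric set
\[
F=\{a\in G:\ d(aD,D)\le\epsilon_0\}.
\]
If $\dist_n(v,w)\le\epsilon_0$ in $SM$, the lifting property shows that $\Theta_n(w)\in F\,\Theta_n(v)F$. Applying this to a maximal $(n,\epsilon_0)$-separated subset of $\Lambda$, we get $\#\Theta_n(\Lambda)\le(\#F)^2s_n(\Lambda,\epsilon_0)$. This completes the proof.
\end{proof}

For $\Lambda=SM$ the theorem gives $\htop(f)\le\hvol(g)$. Together with Manning's opposite inequality \cite{Ma}, this recovers $\htop(f)=\hvol(g)$ in our regularity class.

\subsection{Comparison of metrics}

\begin{proof}[Proof of Corollary~\ref{c.rigid}]
Let $d'$ be the distance of $g'$ on $X$, let $o\in D$, and let $s>\hvol(g')$. The sum $\Sigma=\sum_{a\in G}e^{-s\,d'(o,ao)}$ is finite. Concavity of the logarithm gives
\[
H_\mu(\Theta_n)\le s\int d'(o,\Theta_n(v)o)\,d\mu(v)+\log\Sigma .
\]
The integrand is at most the $g'$-length of $\gamma_v|_{[0,n]}$ plus twice the $d'$-diameter of $D$. By invariance of $\mu$, the mean of this length is $n\int|v|_{g'}\,d\mu$. Part (a) follows from Theorem~\ref{t.formula} on letting $n\to\infty$ and then $s\to\hvol(g')$.

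For (b), write $g=e^{2u}g'$, and denote by $\langle\cdot\rangle$ the average with respect to the volume of $g'$. Then $\langle e^{mu}\rangle=1$ and $u$ is not constant. By Jensen's inequality, $\langle e^{ku}\rangle<1$ for $0<k<m$. Also $h_L(g')=\htop(g')=\hvol(g')>0$, since $g'$ is locally symmetric of negative curvature. Applying (a) to the Liouville measure of $g$ gives
\[
h_L(g)\le\hvol(g')\,\langle e^{(m-1)u}\rangle<\htop(g').
\]
Applying it with the two metrics exchanged gives
\[
\htop(g')=h_L(g')\le\hvol(g)\,\langle e^u\rangle<\htop(g).\qedhere
\]
\end{proof}

\subsection{Measures of maximal entropy}

The counting argument below goes back to Bowen \cite{Bo2}, and was adapted to geodesic flows by Knieper \cite{Kn2}. The new input is the inequality $H_\mu(\Theta_n)\ge n\,h_\mu(f)$, which Theorem~\ref{t.formula} provides for every $n\ge1$. We use the notation and the facts (i)--(iii) of Section~\ref{ss.boundary}.

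\begin{proof}[Proof of Corollary~\ref{c.mme}]
(a) We have $h_\mu(f)=h$. Consider the map
\[
\Pi_n=(\Theta_{-n},\Theta_n)\colon SM\to A_n\times A_n .
\]
By \eqref{e.cocycle}, $\Theta_{2n}\circ f^{-n}=\Theta_{-n}^{-1}\Theta_n$. Hence $H_\mu(\Pi_n)\ge H_\mu(\Theta_{2n})\ge2nh$.

Let $Y\subset\partial X\times\partial X$ be compact and $\nu\times\nu$-null. Let $S_n$ be the set of $(a,b)\in A_n\times A_n$ such that $O(a)\times O(b)$ meets $Y$. By (i), these products overlap with bounded multiplicity and lie in neighborhoods of $Y$ that shrink to $Y$. By (ii), it follows that $\#S_n\le\theta_ne^{2nh}$ for some positive numbers $\theta_n\to0$.

Put $p=\mu\{v: e(\tilde v)\in Y\}$ and $p_n=\mu\{\Pi_n\in S_n\}$. By (i), $p_n\ge p$. Splitting the entropy according to whether $\Pi_n\in S_n$, we get
\[
2nh\le H_\mu(\Pi_n)\le\log2+p_n\log(\theta_ne^{2nh})+(1-p_n)\log(K^2e^{2nh}).
\]
Thus $p\log(1/\theta_n)\le\log(2K^2)$ for all large $n$, and so $p=0$. By inner regularity and $G$-invariance, every $\nu\times\nu$-null Borel set is $e_*\tilde\mu$-null.

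Conversely, let $Y$ be a Borel set that is $e_*\tilde\mu$-null. Then so is the invariant set $GY$. If $Y$ had positive $\nu\times\nu$-measure, the complement of $GY$ would be $\nu\times\nu$-null by (iii), and therefore $e_*\tilde\m u$-null. This is impossible because $\tilde\mu\ne0$.

(b) The set $\cE$ is invariant under the flow. It is Borel, since its complement is a countable union of compact sets. Suppose that $\mu(\cE)>0$. Almost all ergodic components of a measure of maximal entropy have maximal entropy. We may therefore assume that $\mu$ is ergodic, and it suffices to rule out an ergodic measure of maximal entropy $\mu'\ne\mu$.

Given such a $\mu'$, take a flow-invariant Borel set $A\subset\cE$ with $\mu(A)>0$ and $\mu'(A)=0$. Take a compact subset $J$ of the lift of $A$ with $\tilde\mu(J)>0$. By (a), applied to both measures, $\tilde\mu'(e^{-1}(e(J)))>0$. But by the definition of $\cE$, the set $e^{-1}(e(J))$ is the union of the flow lines through $J$, so it lies in the lift of $A$. This is a contradiction.

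Finally, suppose that the lift of $\cE$ contains an open neighborhood $W$ of a vector $v$. Let $\gamma_k$ be geodesics whose pairs of endpoints converge to $e(v)$. They meet a fixed ball, and after reparametrization every limit of them is $\gamma_v$. So $\gamma_k$ has a tangent vector in $W$ for large $k$. Hence there is a neighborhood $N$ of $e(v)$ such that $e^{-1}(N)$ lies in the lift of $\cE$. As $\nu$ has full support, part (a) gives $\mu(\cE)>0$.
\end{proof}

\end{document}
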